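\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\var}{\operatorname{\mathbb{V}ar}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Vs}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The asymptotic null distribution of the quadratic Wasserstein statistic for normal and other log-concave laws\\ in dimensions two, three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

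\begin{abstract}
The null distribution of the Wasserstein test of normality has been known on the real line since 1999. In higher dimensions, limit laws for the quadratic transport cost between a measure and its empirical version were found only recently, for the uniform law on the flat torus. We obtain them in dimensions two, three and four for all nondegenerate normal laws, and more generally for smooth log-concave laws with tails of type $\exp(-|x|^\alpha)$, $\alpha>1$. The tails change the answer. The limit is a series of centered chi-squared variables if $\alpha(4-d)>4$, and it is normal otherwise. For the standard normal law, the variance of $nW_2^2$ is asymptotic to $2\log\log n$, $2\log n$ and $(\log n)^3/24$ for $d=2,3,4$, and the limit theorem survives the estimation of mean and covariance. The proof has a parallel in the quasi-Hadamard differentiation of V-functionals by Beutner and Z\"ahle (\textit{Bernoulli} \textbf{18} (2012) 803--822). After an integration by parts, the remainder of the linearization is controlled by a polynomial weight and by a weighted empirical process.
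\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\mu$ be a probability measure on $\R^d$, let $X_1,X_2,\ldots$ be i.i.d.\ with law $\mu$, and let $\mu_n:=\frac1n\sum_{i=1}^n\delta_{X_i}$. We study the statistic
\begin{equation}\label{eq:T}
\T_n:=n\,W_2^2(\mu_n,\mu),
\end{equation}
where $W_q^q(\nu,\mu)$ is the infimum of $\ex|X-Y|^q$ over all pairs with $X\sim\mu$ and $Y\sim\nu$. It is the cost of a random matching problem in the tradition of \cite{AKT}, and it is also the Wasserstein goodness-of-fit statistic under the null hypothesis. We ask for the order and the limit law of $\T_n-\ex\T_n$, above all when $\mu$ is normal.

For $d=1$ the cost is a squared norm of the quantile process. This led to the limit law of the Wasserstein test of normality in \cite{dBCMR} and to a general theory in \cite{dBGU}. For $d\ge2$ there is no such formula. The central limit theorem of \cite{dBL} degenerates under the null hypothesis, where it only gives $\var\T_n=o(n)$; see also the survey \cite{survey}. Multivariate Wasserstein tests, including one for normality, were proposed in \cite{HMS}, where the absence of an asymptotic null distribution is pointed out. Much more is known about the mean. The linearization suggested in \cite{CLPS} was justified at leading order on compact surfaces in \cite{AST}, and $\ex\T_n$ was investigated for normal and other unbounded samples in \cite{CGPT,Led17,LZ,Tal}. Fluctuations of the linearized cost were studied in \cite{Led19}, and those of the displacement in \cite{GH}.

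The closest results concern the uniform law on the flat torus. Feng and Mordant \cite{FM} found the limit law of the cost there for $d=2,3,4$. It is nonnormal for $d=2,3$, and normal, with a logarithmic correction of the variance, for $d=4$. Feng \cite{Feng} proved asymptotic normality on the torus for $d\ge5$. To our knowledge, neither a limit law for $\T_n$ nor the order of its variance has been available for a measure with unbounded support in a dimension $d\ge2$.

In this article we determine both for $d=2,3,4$ and for a class of log-concave measures that contains all nondegenerate normal laws. The result cannot be read off from the compact case. The formal second derivative of the cost is a V-functional whose kernel is the Green function of the diffusion associated with $\mu$. For a normal law with $d\ge2$, the tails prevent this kernel from being square integrable. The fluctuations then come from regions that move off to infinity, and the limit is normal already in the plane. One has to linearize up to the edge of the sample, where the density changes by a constant factor between neighboring observations.

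Our argument has a parallel in the treatment of unbounded kernels by Beutner and Z\"ahle \cite{BZ12}, which builds on \cite{BZ10}. They differentiate a V-functional only along directions that are controlled with a weight $(1+|x|)^\lambda$, bound the remainder through integration by parts, and so reduce the problem to a weighted empirical process. We linearize the Kantorovich potential, which is the derivative of the cost. Integration by parts turns its linearization error into a Taylor remainder of a test function, and we bound this remainder with the weight $(1+|x|)^{\alpha-1}$. Two further steps are needed. The remainder involves the fourth moment of the optimal displacement, which we obtain from a Moser-type energy inequality. Moreover, the rescaled directions are in general not tight, so the delta method of \cite{BZ10} does not apply as it stands. We replace it by the Efron--Stein inequality, whose use for linearizing transport costs is due to \cite{dBL}.

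Section~\ref{sec:main} contains the assumptions and the main theorem. Section~\ref{sec:ex} works out examples, among them the test of normality. Section~\ref{sec:diff} shows that $\T_n$ fluctuates like a V-statistic, and Section~\ref{sec:V} finds the limit of the latter. The weighted inequalities are proved in Appendix~\ref{app:A}, and the estimates for the smoothed empirical process in Appendix~\ref{app:B}.

\section{Main result}\label{sec:main}

The limit law is stated in Theorem~\ref{thm:main}. We write $\|\cdot\|_q$ for the norm of $L^q(\mu)$ and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\mu)$. Positive constants $c,C$ may change from line to line and depend only on $\mu$ and on fixed exponents. The sample size $n$ is always assumed to be large.

\begin{assumption}\label{ass}
The dimension is $d\in\{2,3,4\}$, and the following hold for some $\alpha>1$.
\begin{enumerate}
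\item[(a)] $\mu$ has a density $\rho=e^{-V}$ with $V\in C^\infty(\R^d)$ convex.
\item[(b)] $x\cdot\nabla V(x)\ge c|x|^\alpha$ for all large $|x|$.
\item[(c)] $|D^2V(x)|\le C(1+|x|)^{\alpha-2}$ for all $x$.
\end{enumerate}
\end{assumption}

No symmetry is required. With the weight
\[
\phi(x):=(1+|x|)^{\alpha-1},
\]
conditions (b) and (c) give $1+|\nabla V|\asymp\phi$, and $V(x)\asymp|x|^\alpha$ for large $|x|$. The operator $L:=\Delta-\nabla V\cdot\nabla$ is essentially self-adjoint on $C_c^\infty\subset L^2(\mu)$ and has a spectral gap \cite{BGL,Bob}. Let $(P_t)$ be its semigroup, and let
\[
Gf:=\int_0^\infty\bigl(P_tf-\langle f,1\rangle\bigr)\dd t
\]
be its Green operator, which is bounded and nonnegative definite on $L^2(\mu)$. Define
\begin{equation}\label{eq:sigma}
\sigma_n^2:=\begin{cases}
\displaystyle\frac2\pi\int_{\{n\rho\ge1\}}(1+|\nabla V|)^{-2}\dd x,&d=2,\\[2.5ex]
\displaystyle\frac1{2\pi}\int_{\{n\rho\ge1\}}(1+|\nabla V|)^{-1}\dd x,&d=3,\\[2.5ex]
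\displaystyle\frac1{16\pi^2}\int_{\{n\rho\ge1\}}\log(n\rho)\dd x,&d=4.
\end{cases}
\end{equation}

\begin{remark}\label{rem:orders}
The set $\{n\rho\ge1\}$ lies between two balls with radii of order $(\log n)^{1/\alpha}$. For $d=2,3$, the order of $\sigma_n^2$ is therefore $1$, $\log\log n$ or $(\log n)^{4/\alpha+d-4}$, according as $\alpha(4-d)$ is larger than, equal to or smaller than $4$. For $d=4$ it is $(\log n)^{4/\alpha+1}$.
\end{remark}

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds.
\begin{enumerate}
\item[(i)] If $\alpha(4-d)\le4$, then $\var\T_n\sim\sigma_n^2\to\infty$ and
\[
\frac{\T_n-\ex\T_n}{\sigma_n}\stackrel{d}{\longrightarrow}N(0,1).
\]
\item[(ii)] If $\alpha(4-d)>4$, then $-L$ has discrete spectrum, its nonzero eigenvalues $\vartheta_1\le\vartheta_2\le\cdots$ satisfy $\var\T_n\to2\sum_j\vartheta_j^{-2}<\infty$, and
\[
\T_n-\ex\T_n\stackrel{d}{\longrightarrow}\sum_{j=1}^\infty\frac{Z_j^2-1}{\vartheta_j},
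\]
where the $Z_j$ are independent and standard normal.
\end{enumerate}
\end{theorem}

\begin{proof}
We first construct the approximating V-statistic. Put
\[
\Lambda:=\log n,\qquad\Gamma:=\Lambda^{1-1/\alpha},\qquad h:=\log(n\rho/\Gamma^d),\qquad\Omega:=\{h\ge0\},
\]
and let $h_+,h_-$ be the positive and negative parts of $h$. The set $\Omega$ is compact and convex. For $y\in\R^d$, let $y^\circ$ be the nearest point of $\Omega$, and let $B_y$ be the ball with center $y^\circ$ and radius
\[
\ell(y):=\Gamma^{-1}e^{-h_+(y)/d}=\bigl(n\rho(y^\circ)\bigr)^{-1/d}.
\]
Let $\kappa_y$ be the $\mu$-density of the uniform distribution on $B_y$. Then $Qf(y):=\langle\kappa_y,f\rangle$ is the Lebesgue average of $f$ over $B_y$. With $\bar\kappa:=\int\kappa_y\dd\mu(y)$, define
\begin{equation}\label{eq:V}
g_n(y,z):=\bigl\langle\kappa_y-\bar\kappa,G(\kappa_z-\bar\kappa)\bigr\rangle,\qquad
\Vs_n:=\frac1n\sum_{i,j=1}^ng_n(X_i,X_j).
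\end{equation}
Lemma~\ref{lem:ES} below gives $\var(\T_n-\Vs_n)=o(\sigma_n^2)$. Lemma~\ref{lem:V} below gives both assertions with $\Vs_n$ in place of $\T_n$. Since $(\sigma_n)$ is bounded in case (ii), the theorem follows from Slutsky's lemma and the triangle inequality in $L^2(\pr)$.
\end{proof}

\begin{remark}\label{rem:H}
We have $\Vs_n=n\|\nabla H\|_2^2$, where
\begin{equation}\label{eq:H}
H:=\frac1n\sum_{i=1}^nG(\kappa_{X_i}-\bar\kappa).
\end{equation}
On the real line and without smoothing, $-H'$ would be the difference of the empirical and the true distribution function, divided by $\rho$. Thus $\nabla H$ plays the part that the weighted empirical process has in \cite{BZ12}.
\end{remark}

\begin{remark}
The centering is the exact mean, which can be simulated. We do not expand it to the precision $\sigma_n$. Nor do we treat $d\ge5$, where our bound for the remainder is no longer smaller than the fluctuations of $\Vs_n$.
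\end{remark}

\section{Examples}\label{sec:ex}

We first evaluate Theorem~\ref{thm:main} for particular measures and then turn to tests.

\subsection{Examples for $\mu$}

\begin{example}[Normal laws]\label{ex:normal}
Let $\mu=N(m,\Sigma)$ with $\Sigma$ positive definite. Assumption~\ref{ass} holds with $\alpha=2$, so case (i) applies in all three dimensions. A linear change of variables in (\ref{eq:sigma}) gives
\[
\var\T_n\sim\begin{cases}
2\det\Sigma\,\log\log n,&d=2,\\[0.5ex]
2\sqrt{\det\Sigma}\;\ex\bigl[|\Sigma^{-1/2}\Theta|^{-1}\bigr]\log n,&d=3,\\[0.5ex]
\frac1{24}\sqrt{\det\Sigma}\,(\log n)^3,&d=4,
\end{cases}
\]
with $\Theta$ uniform on the unit sphere. On the torus \cite{FM}, by comparison, the variance stays bounded for $d=2,3$ and has order $\log n$ for $d=4$. For the planar normal law the mean of $\T_n$ has order $(\log n)^2$ \cite{Led17,Tal}, while its standard deviation has order $\sqrt{\log\log n}$.
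\end{example}

\begin{example}[Exponential power tails]
Let $\rho(x)$ be proportional to $\exp(-(1+|x|^2)^{\alpha/2})$ with $\alpha>1$. The limit is normal exactly for $\alpha\le2$ if $d=2$, exactly for $\alpha\le4$ if $d=3$, and for every $\alpha$ if $d=4$. In the plane, Gaussian tails are thus the critical case.
\end{example}

\subsection{Examples for tests}

Here $\gamma:=N(0,I)$, and $\T_n$ and $\sigma_n$ refer to $\mu=\gamma$.

\begin{example}[Normality with estimated parameters]
Let the data follow any nondegenerate normal law, with sample mean $\bar X$ and sample covariance $S_n:=\frac1n\sum_i(X_i-\bar X)(X_i-\bar X)^\top$. Let $\hat\mu_n$ be the empirical measure of the residuals $S_n^{-1/2}(X_i-\bar X)$. The statistic $\hat\T_n:=nW_2^2(\hat\mu_n,\gamma)$ is of the type proposed in \cite{HMS}. We claim that
\begin{equation}\label{eq:composite}
(\hat\T_n-\ex\T_n)/\sigma_n\stackrel{d}{\longrightarrow}N(0,1).
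\end{equation}
An invertible affine map of the data changes the residuals by an orthogonal matrix, so we may assume that the data follow $\gamma$. Let $\nu$ be centered with covariance $S$, let $(X,Y)$ be an optimal coupling of $(\gamma,\nu)$, and let $A$ be a symmetric matrix. Then
\[
2(Y-X)\cdot AY=Y\cdot AY-X\cdot AX+(Y-X)\cdot A(Y-X).
\]
Hence the law $\nu'$ of $Y+AY$ satisfies
\[
W_2^2(\nu',\gamma)-W_2^2(\nu,\gamma)\le\tr\bigl(A(S-I)\bigr)+\tr(ASA)+|A|\,W_2^2(\nu,\gamma).
\]
Apply this to the centered empirical measure with $A=S_n^{-1/2}-I$, and then to $\hat\mu_n$ with $A=S_n^{1/2}-I$. Both matrices are $O_\pr(n^{-1/2})$. The centered empirical measure has cost $W_2^2(\mu_n,\gamma)-|\bar X|^2$. Moreover, $W_2^2(\mu_n,\gamma)\le W_4^2(\mu_n,\gamma)=o_\pr(\sigma_nn^{-1/2})$ by Lemma~\ref{lem:stoch} and (\ref{eq:b4}). Thus $\hat\T_n-\T_n=O_\pr(1)+o_\pr(\sigma_n)$, which proves (\ref{eq:composite}).
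\end{example}

\begin{example}[Shift alternatives]
Shifting a sample from $\gamma$ by $m_n$ adds exactly $n|m_n|^2+2nm_n\cdot\bar X$ to $\T_n$. If $n|m_n|^2/\sigma_n\to t\in[0,\infty)$, the standardized statistic therefore converges to $N(t,1)$. The test of the simple hypothesis $\gamma$ detects shifts of order $(\sigma_n/n)^{1/2}$, and its power against shifts of order $n^{-1/2}$ tends to its level.
\end{example}

\section{Differentiability of the transport cost}\label{sec:diff}

We now prove that $\T_n$ and $\Vs_n$ have the same fluctuations. Lemmas~\ref{lem:energy}--\ref{lem:replace} are deterministic and hold for any distinct points $X_1,\ldots,X_n$. We abbreviate $W_q:=W_q(\mu_n,\mu)$.

By Kantorovich duality and Brenier's theorem \cite{Vil}, there is a unique function of the form
\[
u(x)=\max_{i\le n}\bigl(w_i-\tfrac12|x-X_i|^2\bigr),\qquad\int u\dd\mu=0,
\]
such that $T(x):=x+v(x)$, with $v:=\nabla u$, is the optimal map from $\mu$ to $\mu_n$. Put
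\[
w(y):=\inf_x\bigl(u(x)+\tfrac12|x-y|^2\bigr)\in[-\infty,\infty).
\]
Then $u+\frac12|\cdot|^2$ is convex, and
\begin{equation}\label{eq:dual}
w\circ T=u+\tfrac12|v|^2\quad\text{a.e.},\qquad\T_n=2\sum_{i=1}^nw(X_i).
\end{equation}
The functions $u$ and $v$ grow polynomially and so lie in every $L^q(\mu)$ with $q<\infty$.

\begin{lemma}\label{lem:energy}
For $k\ge2$,
\[
\int\bigl(|u|^{k-1}|v|^2+|v|^{2k}\bigr)\dd\mu\le C\bigl(\|u\|_k^{k-1}W_{2k}^2+W_{2k}^{2k}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Phi(t):=|t|^{k-1}t$, and let $(X,Y)$ be a coupling of $(\mu,\mu_n)$ that is optimal for $W_{2k}$. As $\Phi$ is increasing, (\ref{eq:dual}) and the definition of $w$ give
\[
\int\Phi\bigl(u+\tfrac12|v|^2\bigr)\dd\mu=\ex\,\Phi(w(Y))\le\ex\,\Phi\bigl(u(X)+\tfrac12|X-Y|^2\bigr).
\]
Subtract $\int\Phi(u)\dd\mu$, use $\Phi(t+s)-\Phi(t)\asymp s|t|^{k-1}+s^k$ for $t\in\R$ and $s\ge0$, and apply H\"older's inequality.
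\end{proof}

The next lemma needs a length scale and a measure of local crowding. With $\delta:=\min\{1/\alpha,1-1/\alpha\}$, set
\[
\lambda:=\ell\,(1+h_-)^{1+1/\delta}\times\begin{cases}\log(e/\ell),&d=2,\\1,&d=3,4.\end{cases}
\]
Lemma~\ref{lem:geom} shows that $|z-y|\le C\lambda(y)$ for $z\in B_y$, and that $Q$ is bounded on $L^q(\mu)$ uniformly in $n$. Let $B_y'$, $\kappa_y'$ and $Q'$ be defined as $B_y$, $\kappa_y$ and $Q$, but with the larger radius $\ell':=(1+h_+)^{1/d}\ell\le\Gamma^{-1}$. Let $N_i$ be the number of $j$ for which $B_{X_j}$ meets $B_{X_i}$, and let $N_i'$ be the corresponding number for the larger balls. Define
\[
J:=\{i:N_i>\log^2\Lambda\},\qquad
K:=\log^2\Lambda+\max_{i\le n}\frac{N_i'}{1+h_+(X_i)},\qquad
D:=\sum_{i\in J}\ell'(X_i)^4 .
\]
Balls that contain a common point meet each other, and $h_+\le C\Lambda$. Hence Lemma~\ref{lem:geom}(a) gives the pointwise bounds
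\begin{equation}\label{eq:dens}
\frac1n\sum_{i\notin J}\kappa_{X_i}\le CK,\qquad
\frac1n\sum_{i=1}^n\kappa'_{X_i}\le CK,\qquad
\frac1n\sum_{i=1}^n\kappa_{X_i}\le CK\Lambda .
\end{equation}

The following estimate is our substitute for quasi-Hadamard differentiability. It compares the potential $u$ with the linear statistic $H$ from (\ref{eq:H}).

\begin{lemma}\label{lem:diff}
We have
\[
\|u-H\|_2^2\le CK\Bigl(\|v\|_4^4+\int\lambda^4\dd(\mu_n+\mu)+\frac{\Lambda D}{n}\Bigr).
\]
\end{lemma}

\begin{proof}
Both $u$ and $H$ are centered, and $LC_c^\infty$ is dense among the centered functions in $L^2(\mu)$. It thus suffices to bound $\langle H-u,-L\xi\rangle$ for $\xi\in C_c^\infty$ with $\|L\xi\|_2\le1$. Put
\[
r(x,y):=Q\xi(y)-\xi(x)-\nabla\xi(x)\cdot(y-x).
\]
Integration by parts yields
\begin{equation}\label{eq:ibp}
\langle H-u,-L\xi\rangle=\int Q\xi\dd(\mu_n-\mu)-\int\nabla\xi\cdot v\dd\mu
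=\int\bigl(r(x,T(x))-r(x,x)\bigr)\dd\mu(x).
\end{equation}

\textit{Step 1.} We bound $r$ pointwise. Let $m$ be the function of Lemma~\ref{lem:taylor}(b), so that $\|m\|_2\le C$. Averaging (\ref{eq:taylor2}) over $B_y$ gives
\begin{equation}\label{eq:ball}
|Q\xi(y)-\xi(x)-\nabla\xi(x)\cdot(y^\circ-x)|\le\bigl(|y^\circ-x|+\ell(y)\bigr)^2\bigl(m(x)+Qm(y)\bigr),
\end{equation}
and likewise for $Q'$ and $\ell'$. If $y\ne y^\circ$, then $\ell(y)=\Gamma^{-1}$, and either $|x-y|\ge1$ or $\phi(x)\ge c\Gamma$. In both cases $1/\phi(x)\le C(|x-y|+\lambda(y))$. Since $\phi|\nabla\xi|\le m$, it follows that
\[
|\nabla\xi(x)|\,|y-y^\circ|\le C\bigl(|x-y|^2+\lambda(y)^2\bigr)m(x).
\]
Consequently,
\begin{equation}\label{eq:r1}
|r(x,y)|\le C\bigl(|x-y|^2+\lambda(y)^2\bigr)\bigl(m(x)+Qm(y)\bigr).
\end{equation}
Subtracting the two versions of (\ref{eq:ball}) and averaging over $x\in B_y$ gives $|Q\xi-Q'\xi|\le C\ell'^2(Qm+Q'm)$. Repeating the proof of (\ref{eq:r1}) with $Q'$, we therefore also get
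\begin{equation}\label{eq:r2}
|r(x,y)|\le C\bigl(|x-y|^2+\lambda(y)^2\bigr)\bigl(m(x)+Q'm(y)\bigr)+C\ell'(y)^2\bigl(m(x)+Qm(y)+Q'm(y)\bigr).
\end{equation}

\textit{Step 2.} By Jensen's inequality and (\ref{eq:dens}),
\[
\frac1n\sum_{i\notin J}Qm(X_i)^2+\frac1n\sum_{i=1}^nQ'm(X_i)^2\le CK,\qquad
\frac1n\sum_{i=1}^nQm(X_i)^2\le CK\Lambda .
\]
Also $\|Qm\|_2\le C$. In (\ref{eq:ibp}), we bound $r(x,T(x))$ by (\ref{eq:r2}) when $T(x)=X_i$ with $i\in J$, and we bound all other terms by (\ref{eq:r1}). Since $T$ maps $\mu$ to $\mu_n$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Next we estimate the effect of replacing one observation. The potential $w$ is not sufficient for this, because it equals $-\infty$ outside the convex hull of the sample. We truncate it.

\begin{lemma}\label{lem:replace}
Let $k\ge2$, $\theta:=n^{1/k}\|u\|_k$ and $w^*:=\max\{w,-2\theta\}$.
\begin{enumerate}
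\item[(a)] If $\T_n'$ is the cost after $X_1$ has been replaced by a point $y$, then $\T_n'\ge\T_n+2w^*(y)-2w(X_1)$.
\item[(b)] $\|(u-w^*)_+\|_2^2\le C(1+\Gamma^4\theta^2)\|v\|_4^4+C\theta^2/n$.
\item[(c)] $\theta^k\le C\bigl(\Gamma^{-2}+n^{1/4}\|u\|_2\bigr)^{k-2}\,n\|u\|_2^2+nW_{2k}^{2k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Weak duality for the pair $(w,u)$ gives $\frac12\T_n'\ge\sum_{i\ge2}w(X_i)+w(y)$. The pair $(\max\{w,-\theta\},\max\{u,-\theta\})$ is also admissible, and
\[
n\int\max\{u,-\theta\}\dd\mu=n\int(-\theta-u)_+\dd\mu\le n\theta^{1-k}\|u\|_k^k=\theta .
\]
Hence $\frac12\T_n'\ge\sum_{i\ge2}w(X_i)-2\theta$ as well. Now use (\ref{eq:dual}).

(b) There is a constant $A=A(d)$ with the following property. If $\psi$ is convex and the average of $|\nabla\psi(z)-z|$ over $|z|<2$ is at most $1/A$, then $\psi>\psi(0)$ on the unit sphere. Otherwise, by the Poincar\'e inequality, a sequence of counterexamples would converge to $\frac12|z|^2$ in $L^1$ after addition of constants. By convexity it would converge locally uniformly, which is a contradiction.

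Let $\M$ be the maximal operator of Lemma~\ref{lem:weight}, and put $E:=\{2A\phi\,\M v>1\}$. Take $y\notin E$ such that $v$ is continuous near $y$; then $|v(y)|\le\M v(y)$. Let $s:=A\,\M v(y)>0$. The property above applies to the convex function $\psi(z):=s^{-2}u(y+sz)+\frac12|z|^2$. Its infimum over $\R^d$ is therefore attained in the unit ball and is at least $\psi(0)-|\nabla\psi(0)|$. This means that
\[
u(y)-w(y)\le s|v(y)|\le A\,\M v(y)^2 .
\]
So the complement of $E$ contributes at most $C\|v\|_4^4$. On $E$ we use $u-w^*\le3\theta+|u|\eins_{\{|u|>\theta\}}$. The last term has squared $L^2(\mu)$-norm at most $\theta^{2-k}\|u\|_k^k=\theta^2/n$. Finally, $\mu(\phi>C\Gamma)\le1/n$ for large $C$, so Markov's inequality gives $\mu(E)\le C\Gamma^4\|v\|_4^4+1/n$.

(c) Let $s:=A\Gamma^{-2}+n^{1/4}\|u\|_2$, with a new constant $A$, and let $f:=(|u|^{(k+1)/2}-s^{(k+1)/2})_+$. Then $\mu(f\ne0)\le n^{-1/2}$, and $f^2\ge\frac s2|u|^k$ on $\{|u|>2s\}$. Lemmas~\ref{lem:weight}(c) and \ref{lem:energy} and Young's inequality give
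\[
A\int_{\{|u|>2s\}}|u|^k\dd\mu\le2\Gamma^2\|f\|_2^2\le C\int|u|^{k-1}|v|^2\dd\mu\le C_0\bigl(\|u\|_k^k+W_{2k}^{2k}\bigr),
\]
where $C_0$ does not depend on $A$. Choose $A=2C_0$. The integral of $|u|^k$ over $\{|u|\le2s\}$ is at most $(2s)^{k-2}\|u\|_2^2$. Hence $\|u\|_k^k\le2(2s)^{k-2}\|u\|_2^2+W_{2k}^{2k}$.
\end{proof}

We return to the random sample. For nonnegative random variables $Y_n$ and numbers $a_n>0$, write $Y_n\preceq a_n$ if
\[
\ex[Y_n^j]^{1/j}=O(a_n\Lambda^\varepsilon)\qquad\text{for all }j\ge1\text{ and }\varepsilon>0 .
\]
Such bounds may be added, multiplied and raised to positive powers. For $q\ge4$, put $b_q:=\Gamma^{-q}\Lambda^{d-1}$ if $q>d$, and $b_4:=\Gamma^{-4}\Lambda^4$ if $d=4$. Remark~\ref{rem:orders} shows that
\begin{equation}\label{eq:b4}
\Gamma^{-4}\le b_4\le C\sigma_n^2/\Lambda,\qquad\Gamma^4\sigma_n^2\le C\Lambda^5 .
\end{equation}

\begin{lemma}\label{lem:ES}
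For every $\varepsilon>0$ we have $\var(\T_n-\Vs_n)=O(\sigma_n^2\Lambda^{-1/4+\varepsilon})$.
\end{lemma}

\begin{proof}
\textit{Step 1.} By Lemma~\ref{lem:stoch} and (\ref{eq:b4}), we have $K\preceq1$, $n\|H\|_2^2\preceq\sigma_n^2$ and
\[
Y_n:=nW_4^4+n\|\nabla H\|_4^4+n\int\lambda^4\dd(\mu_n+\mu)+\Lambda D\preceq\sigma_n^2/\Lambda .
\]
Lemma~\ref{lem:energy} with $k=2$ gives $n\|v\|_4^4\le C(n\|u\|_2^2Y_n)^{1/2}+CY_n$. Insert this into Lemma~\ref{lem:diff} and absorb the term containing $u$. The result is $n\|u\|_2^2\le4n\|H\|_2^2+CK^2Y_n$. Going back through the two lemmas, we obtain
\begin{equation}\label{eq:apriori}
n\|u\|_2^2\preceq\sigma_n^2,\qquad n\|v\|_4^4+n\|u-H\|_2^2\preceq\sigma_n^2\Lambda^{-1/2}.
\end{equation}
Fix $k=40$ in Lemma~\ref{lem:replace}. Part (c) of that lemma, Lemma~\ref{lem:stoch} and (\ref{eq:b4}) give
\[
\theta^k\preceq\Gamma^{4-2k}\sigma_n^2+b_{2k}\le C\Gamma^{-2k}\Lambda^5 .
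\]
Thus $\Gamma^4\theta^2\preceq\Lambda^{1/4}$, and part (b) yields
\begin{equation}\label{eq:fresh}
n\|(u-w^*)_+\|_2^2\preceq\sigma_n^2\Lambda^{-1/4}.
\end{equation}

\textit{Step 2.} Let $m$ be the function of Lemma~\ref{lem:taylor}(a) for $\xi=H$ and $q=4$. Then
\[
|QH(y)-H(x)|\le C\bigl(|x-y|+\lambda(y)\bigr)\bigl(m(x)+Qm(y)\bigr).
\]
Taking $y=x$ gives
\begin{equation}\label{eq:QH}
n\|QH-H\|_2^2\le CY_n\preceq\sigma_n^2/\Lambda .
\end{equation}
By (\ref{eq:dens}), $\int(Qm)^4\dd\mu_n\le CK\Lambda\|\nabla H\|_4^4$. Taking $y=T(x)$ therefore gives
\[
n\|(QH)\circ T-H\|_2^2\le C\bigl(n\|v\|_4^4+Y_n\bigr)^{1/2}(K\Lambda Y_n)^{1/2}\preceq\sigma_n^2\Lambda^{-1/4}.
\]
Together with (\ref{eq:dual}) and (\ref{eq:apriori})--(\ref{eq:QH}), this proves
\begin{equation}\label{eq:both}
n\int(w-QH)^2\dd\mu_n+n\|(QH-w^*)_+\|_2^2\preceq\sigma_n^2\Lambda^{-1/4}.
\end{equation}

\textit{Step 3.} Replace $X_1$ by an independent copy $X'$, and mark the resulting statistics by a prime. With $f:=\kappa_{X'}-\kappa_{X_1}$,
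\[
\Vs_n'-\Vs_n=2QH(X')-2QH(X_1)+n^{-1}\langle f,Gf\rangle .
\]
By Lemma~\ref{lem:green}(a), the last term is at most $C(\lambda(X_1)^2+\lambda(X')^2)$. For $Z:=\T_n-\Vs_n$, Lemma~\ref{lem:replace}(a) now gives
\[
Z-Z'\le2(w-QH)(X_1)+2(QH-w^*)(X')+C\bigl(\lambda(X_1)^2+\lambda(X')^2\bigr).
\]
For a symmetric statistic, the Efron--Stein inequality \cite[Theorem 3.1]{BLM} reads $\var Z\le n\,\ex[(Z-Z')_+^2]$. The functions $w$, $w^*$ and $H$ are symmetric in the sample and independent of $X'$. Hence
\[
\var Z\le Cn\,\ex\int(w-QH)^2\dd\mu_n+Cn\,\ex\|(QH-w^*)_+\|_2^2+Cn\|\lambda\|_4^4,
\]
and the claim follows from (\ref{eq:both}) and Step 1.
\end{proof}

\section{Asymptotic distribution of the V-statistic}\label{sec:V}

\begin{lemma}\label{lem:V}
Assertions (i) and (ii) of Theorem~\ref{thm:main} hold for $\Vs_n$ in place of $\T_n$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:geom}(b) and \ref{lem:green}(a), $0\le g_n(y,y)\le Cn\lambda(y)^2+C$. The diagonal part of $\Vs_n$ thus has variance at most $Cn\|\lambda\|_4^4+C/n=o(\sigma_n^2)$. It remains to consider
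\[
U_n:=\frac1n\sum_{i\ne j}g_{ij},\qquad g_{ij}:=g_n(X_i,X_j).
\]
The kernel $g_n$ is symmetric and centered in each variable, so $\var U_n=2(1-1/n)s_n^2$ with $s_n^2:=\ex g_{12}^2$. Its integral operator on $L^2(\mu)$ is $\Pi QGQ^*\Pi$, where $\Pi$ is the projection on the centered functions. The norm of this operator is bounded in $n$.

(i) We have $s_n^2=n\,\ex\|\Pi QH\|_2^2$ and $\Pi H=H$. Moreover,
\[
n\,\ex\|H\|_2^2=\int\|G\kappa_y\|_2^2\dd\mu(y)-\|G\bar\kappa\|_2^2\sim\tfrac12\sigma_n^2
\]
by Lemma~\ref{lem:HS}, because $\|G\bar\kappa\|_2\le C$. So (\ref{eq:QH}) gives $2s_n^2\sim\sigma_n^2\to\infty$. By de Jong's theorem \cite[Proposition 3.2]{dJ}, $U_n/(\sqrt2s_n)$ is asymptotically standard normal provided that
\begin{equation}\label{eq:dJ}
n^{-2}\ex[g_{12}^4]+n^{-1}\ex[g_{12}^2g_{13}^2]+\ex[g_{12}g_{23}g_{34}g_{41}]=o(s_n^4).
\end{equation}
Since $\|\kappa_y-\bar\kappa\|_2^2\le Cn$, we have $|g_n|\le Cn$ and $\|g_n(y,\cdot)\|_2^2\le Cn$. Hence the first two terms in (\ref{eq:dJ}) are $O(s_n^2)$. The third is the trace of the fourth power of the operator, and so it is $O(s_n^2)$ too.

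(ii) By Lemma~\ref{lem:HS}, $G$ is a Hilbert--Schmidt operator. Its kernel $g$ has the nonzero eigenvalues $1/\vartheta_j$. For bounded continuous $f$, we have $Qf\to f$ boundedly and pointwise. As $Q$ is uniformly bounded, it converges strongly to the identity. Therefore $QG\to G$ in Hilbert--Schmidt norm, and then also $\Pi QGQ^*\Pi\to G$. In other words, $g_n\to g$ in $L^2(\mu\otimes\mu)$, and $U_n-\frac1n\sum_{i\ne j}g(X_i,X_j)\to0$ in $L^2(\pr)$. The last sum converges in law to $\sum_j(Z_j^2-1)/\vartheta_j$ by the limit theorem for degenerate U-statistics with square integrable kernel \cite[Section 5.5.2]{Ser}.
\end{proof}

\appendix

\section{Weighted inequalities}\label{app:A}

We use two standard consequences of log-concavity \cite{BGL,Bob}. The first is the Poincar\'e inequality $\|f-\langle f,1\rangle\|_q\le C\|\nabla f\|_q$ for $1\le q<\infty$. The second is $\|D^2\xi\|_2\le\|L\xi\|_2$ for $\xi\in C_c^\infty$. Let $M_sf(x)$ be the supremum of the Lebesgue averages of $|f|$ over the balls with center $x$ and radius at most $s$.

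\begin{lemma}\label{lem:weight}
Let $1<q<\infty$.
\begin{enumerate}
\item[(a)] $\|\phi f\|_q\le C(\|f\|_q+\|\nabla f\|_q)$ for locally Lipschitz $f$.
\item[(b)] The operator $\M f(x):=M_{1/\phi(x)}f(x)$ is bounded on $L^q(\mu)$.
\item[(c)] If $f\in L^2(\mu)$ is locally Lipschitz and $\mu(f\ne0)\le n^{-1/2}$, then $\Gamma\|f\|_2\le C\|\nabla f\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After multiplication by cutoff functions, we may assume that $f$ has compact support. Let $\omega:=(1+|\nabla V|^2)^{1/2}\asymp\phi$. Integration by parts gives
\[
\int|\nabla V|^2\omega^{q-2}|f|^q\dd\mu=\int\operatorname{div}\bigl(\omega^{q-2}|f|^q\nabla V\bigr)\dd\mu .
\]
Since $|D^2V|\le C\omega$, it follows that $\|\omega f\|_q^q\le C\int|\omega f|^{q-1}(|f|+|\nabla f|)\dd\mu$. Now use H\"older's inequality.

(b) The oscillation of $V$ on the ball with center $x$ and radius $1/\phi(x)$ is bounded. On the layer $\{j\le V<j+1\}$, the function $\M f$ is thus dominated by the Hardy--Littlewood maximal function of $f\eins_{\{|V-j|\le C\}}$. Apply the maximal theorem, multiply by $e^{-j}$ and sum over $j$.

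(c) Let $B$ be the centered ball of radius $\varepsilon\Lambda^{1/\alpha}$, with $\varepsilon>0$ so small that $\rho\ge n^{-1/20}$ on $2B$. Choose $\chi$ with $\eins_B\le\chi\le\eins_{2B}$ and $|\nabla\chi|\le1$. The set $\{\chi f\ne0\}$ has Lebesgue measure at most $n^{-9/20}$. As $d\le4$, the Euclidean Faber--Krahn inequality gives
\[
\int_Bf^2\dd\mu\le Cn^{-9/40}\int|\nabla(\chi f)|^2\dd x\le Cn^{-7/40}\bigl(\|f\|_2^2+\|\nabla f\|_2^2\bigr).
\]
Outside $B$ we have $\phi\ge c\Gamma$. With (a), this gives $\|f\|_2^2\le C\Gamma^{-2}(\|f\|_2^2+\|\nabla f\|_2^2)$, and the claim follows because $\Gamma\to\infty$.
\end{proof}

We now extend to $\mu$ the classical pointwise inequality \cite{BH}
\begin{equation}\label{eq:BH}
|\xi(y)-\xi(x)|\le C|x-y|\bigl(M_{2|x-y|}\nabla\xi(x)+M_{2|x-y|}\nabla\xi(y)\bigr),\qquad\xi\in C^1 .
\end{equation}
For inequalities of type (a) below in Gaussian spaces, see \cite{ABT}.

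\begin{lemma}\label{lem:taylor}
\begin{enumerate}
\item[(a)] Let $1<q<\infty$ and $\xi\in C^1$ with $\nabla\xi\in L^q(\mu)$. There is a function $m\ge0$ with $\|m\|_q\le C\|\nabla\xi\|_q$ and
\[
|\xi(y)-\xi(x)|\le|x-y|\bigl(m(x)+m(y)\bigr)\qquad\text{for all }x,y .
\]
\item[(b)] Let $\xi\in C_c^\infty$. There is a function $m\ge\phi|\nabla\xi|$ with $\|m\|_2\le C\|L\xi\|_2$ and
\begin{equation}\label{eq:taylor2}
|\xi(y)-\xi(x)-\nabla\xi(x)\cdot(y-x)|\le|x-y|^2\bigl(m(x)+m(y)\bigr)\qquad\text{for all }x,y .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Subtract from $\xi$ its mean. Call $x,y$ close if $2|x-y|\max\{\phi(x),\phi(y)\}\le1$. Since $\phi\ge1$, and $\phi(x)\asymp\phi(y)$ for $|x-y|\le1$, all other pairs satisfy
\begin{equation}\label{eq:far}
|x-y|\min\{\phi(x),\phi(y)\}\ge c .
\end{equation}

(a) Take $m:=C(\M\nabla\xi+\phi|\xi|)$. Use (\ref{eq:BH}) for close pairs, and the triangle inequality with (\ref{eq:far}) for the others. The norm bound follows from Lemma~\ref{lem:weight} and the Poincar\'e inequality.

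(b) Applying (a) to the components of $\nabla\xi$, we find $m_1$ with $\|m_1\|_2\le C\|D^2\xi\|_2$ and $|\nabla\xi(z)-\nabla\xi(x)|\le|z-x|(m_1(z)+m_1(x))$. Take
\[
m:=C\bigl(m_1+\M m_1+\phi|\nabla\xi|+\phi^2|\xi|\bigr).
\]
For close pairs, apply (\ref{eq:BH}) to $z\mapsto\xi(z)-\nabla\xi(x)\cdot z$. On the balls that occur, the gradient of this function is at most $3|x-y|(m_1(z)+m_1(x))$, which gives (\ref{eq:taylor2}). For the other pairs, bound the three terms separately by means of (\ref{eq:far}). Lemma~\ref{lem:weight}(a), applied to $\xi$, $\nabla\xi$ and $\phi\xi$, and Lemma~\ref{lem:weight}(b) give
\[
\|m\|_2\le C\bigl(\|\xi\|_2+\|\nabla\xi\|_2+\|D^2\xi\|_2\bigr)\le C\|L\xi\|_2 .\qedhere
\]
\end{proof}

\section{Estimates for the smoothed empirical process}\label{app:B}

We start with some geometry. On $\partial\Omega$ we have $|x|\asymp\Lambda^{1/\alpha}$ and $|\nabla V|\asymp\Gamma$. Within distance one of $\Omega$ we have $|\nabla V|\le C\Gamma$. By Assumption~\ref{ass}(b) and polar coordinates, the layer $\{j\le V<j+1\}$ has volume at most $Cj^{d/\alpha-1}$ for large $j$. Hence, for fixed $a>0$ and for $1\le t\le\Lambda/2$,
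\begin{equation}\label{eq:vol}
\Gamma^d|\Omega|\le C\Lambda^d,\qquad\Gamma^d\int e^{-a|h|}\dd x\le C\Lambda^{d-1},\qquad\Gamma^d\bigl|\{|h|\le t\}\bigr|\le Ct\Lambda^{d-1}.
\end{equation}

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item[(a)] We have $\kappa_y\le Cn\eins_{B_y}$ and $\kappa_y'\le Cn(1+h_+(y))^{-1}\eins_{B_y'}$. If $B_y'$ meets $B_z'$, then $|h_+(y)-h_+(z)|\le C$. For $z\in B_y$ we have $|z-y|\le C\lambda(y)$.
\item[(b)] We have $n\mu\{z:B_z\cap B_y\ne\emptyset\}\le C$ and $n\mu\{z:B_z'\cap B_y'\ne\emptyset\}\le C(1+h_+(y))$. In particular, $\bar\kappa\le C$ and $\|Qf\|_q\le C\|f\|_q$ for $q\ge1$.
\item[(c)] $n\|\lambda\|_q^q\le Cb_q(\log\Lambda)^q$ for $q\ge4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) All radii are at most $\Gamma^{-1}$, so $V$ has bounded oscillation on each ball. This gives the first three claims, because $n\rho(y^\circ)\ell(y)^d=1$ and $h(y^\circ)=h_+(y)$. For $y\notin\Omega$, the vector $y-y^\circ$ is a positive multiple of $\nabla V(y^\circ)$. Convexity then gives
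\begin{equation}\label{eq:outside}
h_-(y)\ge c\Gamma|y-y^\circ|,
\end{equation}
and the last claim follows.

(b) By (a), balls that meet have comparable radii. The points $z\in\Omega$ therefore contribute at most $Cn\rho(y^\circ)\ell(y)^d$ and $Cn\rho(y^\circ)\ell'(y)^d$, respectively. For the relevant points $z\notin\Omega$, we have $|z^\circ-y^\circ|\le2/\Gamma$. So (\ref{eq:outside}) gives $n\rho(z)\le C\Gamma^de^{-c\Gamma|z-y^\circ|}$, which has a bounded integral. The bound for $\bar\kappa$ now follows from (a), and the bound for $Q$ from Jensen's inequality.

(c) We have $n\rho\,\ell^q=\Gamma^{d-q}\exp(h-qh_+/d)$. For $q>d$ the exponential is at most $e^{-c|h|}$. Also $\lambda/\ell\le C(1+|h|)^C\log\Lambda$, so (\ref{eq:vol}) applies. For $q=d=4$ the same argument covers the complement of $\Omega$, and $\Omega$ contributes exactly $|\Omega|$.
\end{proof}

Let $p_t(x,z)$ be the kernel of $P_t$ with respect to $\mu$. Multiplication by $\sqrt\rho$ transforms $-L$ into $-\Delta+U$, where $U:=\frac14|\nabla V|^2-\frac12\Delta V$ satisfies $c\phi^2-C\le U\le C\phi^2$. The Feynman--Kac formula \cite{Sim} states that
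\begin{equation}\label{eq:FK}
\sqrt{\rho(x)\rho(z)}\,p_t(x,z)=(4\pi t)^{-d/2}e^{-|x-z|^2/(4t)}\,\ex\exp\Bigl(-\int_0^tU(\beta_s)\dd s\Bigr),
\end{equation}
where $\beta$ is the bridge from $x$ to $z$, in time $t$, of the Brownian motion with generator $\Delta$. For $t\le1$ and $|x-z|\le2$, this bridge enters the centered ball of radius $|x|/2$ with probability at most $Ce^{-c|x|^2}$. In this range we therefore have
\begin{equation}\label{eq:heat}
\sqrt{\rho(x)\rho(z)}\,p_t(x,z)\le Ct^{-d/2}\bigl(e^{-ct\phi(x)^2}+e^{-c|x|^2}\bigr).
\end{equation}
For $y\in\Omega$, put $A_t(y):=\rho(y)\langle\kappa_y,P_t\kappa_y\rangle$. This is the average of $\rho(y)p_t(x,z)$ over $x,z\in B_y$. From $\|\kappa_y\|_2^2\le Cn$ and (\ref{eq:heat}),
\begin{equation}\label{eq:At}
A_t(y)\le C\min\bigl\{\ell(y)^{-d},\;t^{-d/2}\bigl(e^{-ct\phi(y)^2}+e^{-c|y|^2}\bigr)\bigr\},\qquad t\le1 .
\end{equation}

\begin{lemma}\label{lem:green}
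\begin{enumerate}
\item[(a)] $\langle\kappa_y,G\kappa_y\rangle\le Cn\lambda(y)^2$ for all $y$.
\item[(b)] If $\|f\|_2\le1$ and $|f|\le\sqrt n$, then $Gf\in C^1$ and $|\nabla Gf|\le C\sqrt n\,\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Note that $\kappa_y=\kappa_{y^\circ}$. By the spectral gap and (\ref{eq:At}),
\[
\langle\kappa_y,G\kappa_y\rangle\le C\int_0^1\langle\kappa_y,P_t\kappa_y\rangle\dd t\le Cn\int_0^1\min\{1,\ell(y)^dt^{-d/2}\}\dd t\le Cn\lambda(y)^2 .
\]

(b) Convexity of $V$ implies the gradient bounds $2t|\nabla P_tf|^2\le P_t(f^2)$ and $|\nabla P_tf|\le P_{t/2}|\nabla P_{t/2}f|$; see \cite{BGL}. The spectral gap gives $\|\nabla P_{t/2}f\|_2\le Ct^{-1/2}e^{-ct}$. Since $\|p_{t/2}(x,\cdot)\|_2^2=p_t(x,x)$, we obtain
\begin{equation}\label{eq:grad}
|\nabla P_tf(x)|\le Ct^{-1/2}\min\bigl\{\sqrt n,\;e^{-ct}p_t(x,x)^{1/2}\bigr\}.
\end{equation}
Now $p_t(x,x)$ is nonincreasing in $t$, and $1/\rho=n\ell^de^{h_-}$. So (\ref{eq:heat}) gives
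\begin{equation}\label{eq:diag}
p_t(x,x)\le Cn\ell^d(t\wedge1)^{-d/2}\cdot e^{h_-}\bigl(e^{-c(t\wedge1)\phi^2}+e^{-c|x|^2}\bigr),
\end{equation}
with all functions evaluated at $x$. These bounds justify differentiation under the integral that defines $Gf$. We integrate (\ref{eq:grad}), using the first entry of the minimum for $t\le t_0$ and the second for $t>t_0$. The first part is at most $C\sqrt{nt_0}$.

Suppose first that $h_-\le\Lambda^\delta$. Take $t_0:=A(1+h_-)\ell^2\le1$ with a large constant $A$. Outside $\Omega$ we have $\phi\ge c\Gamma$ and $|x|^2\ge c\Lambda^{2/\alpha}$. Hence, for $t\ge t_0$, the factor after the dot in (\ref{eq:diag}) is bounded; inside $\Omega$ this is trivial. The second part is then at most
\[
C\sqrt n\,\ell^{d/2}\int_{\ell^2}^\infty t^{-1/2}(t\wedge1)^{-d/4}e^{-ct}\dd t\le C\sqrt n\,\lambda ,
\]
and $\sqrt{t_0}\le C\lambda$. If $h_->\Lambda^\delta$, take $t_0:=Ah_-$ with $A$ large. The second part is then at most $C\sqrt n$, and the total is at most $C\sqrt{nh_-}$. This is at most $C\sqrt n\,\lambda$, because $1/\ell=\Gamma\le h_-^{1/\delta}$.
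\end{proof}

\begin{lemma}\label{lem:HS}
If $\alpha(4-d)\le4$, then $\int\|G\kappa_y\|_2^2\dd\mu(y)\sim\frac12\sigma_n^2$. If $\alpha(4-d)>4$, then $G$ is a Hilbert--Schmidt operator and the integral is bounded in $n$.
\end{lemma}

\begin{proof}
For $y\in\Omega$, put $\Psi(y):=\rho(y)\|G\kappa_y\|_2^2$. The spectral theorem and the spectral gap give
\begin{equation}\label{eq:Psi}
\Psi(y)=\int_0^\infty t\bigl(A_t(y)-\rho(y)\bigr)\dd t=\int_0^1tA_t(y)\dd t+O\bigl(A_1(y)+\rho(y)\bigr).
\end{equation}
By (\ref{eq:At}), the error decays faster than any power of $|y|$, uniformly in $n$.

\textit{Step 1: $d=2,3$.} From (\ref{eq:At}) we get $\Psi\le C\phi^{d-4}$. The same computation with (\ref{eq:heat}) gives
\[
\tr G^2=\int\!\!\int_0^\infty t\bigl(p_t(y,y)-1\bigr)\dd t\dd\mu(y)\le C\int\phi^{d-4}\dd y .
\]
This is finite if $\alpha(4-d)>4$. The integral in the lemma is the squared Hilbert--Schmidt norm of $QG$, so the second assertion follows.

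Now let $|y|\to\infty$ and $h(y)\to\infty$, and write $\omega:=|\nabla V(y)|$. Then $\omega\ell(y)\le Ce^{-h(y)/d}\to0$. By Assumption~\ref{ass}(c), $\omega^{-2}U(y+z/\omega)\to\frac14$ locally uniformly in $z$. Since $U$ is bounded below, Brownian scaling and bounded convergence in (\ref{eq:FK}) give
\[
\omega^{-d}A_{s/\omega^2}(y)\to(4\pi s)^{-d/2}e^{-s/4}\qquad\text{for every }s>0 .
\]
Substitute $t=s/\omega^2$ in (\ref{eq:Psi}). By (\ref{eq:At}), the rescaled integrand is dominated by $Cs^{1-d/2}e^{-cs}$, up to a term whose integral tends to zero. Hence
\[
\omega^{4-d}\Psi(y)\to\int_0^\infty s(4\pi s)^{-d/2}e^{-s/4}\dd s=\begin{cases}1/\pi,&d=2,\\1/(4\pi),&d=3.\end{cases}
\]
Suppose that $\sigma_n\to\infty$, and fix $M$. The set $\{|y|\le M\}$ contributes $O(1)$ to the integral of $\phi^{d-4}$. By (\ref{eq:vol}), the set $\{-d\log\Gamma\le h\le M\}$ contributes $O(b_4\log\Lambda)$. Both are $o(\sigma_n^2)$ by (\ref{eq:b4}). As $\{n\rho\ge1\}=\{h\ge-d\log\Gamma\}$, we conclude that $\int_\Omega\Psi\dd y\sim\frac12\sigma_n^2$. The complement of $\Omega$ contributes $\int_{\Omega^c}\Psi(y^\circ)e^{h(y)}\dd y\le Cb_4$.

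\textit{Step 2: $d=4$.} Let $y\in\Omega$ and $\ell^2\le t\le\Gamma^{-2}$. The expectation in (\ref{eq:FK}) is at most $e^{Ct}$, and by Jensen's inequality it is at least $1-Ct\Gamma^2$. On $B_y$ we have $\rho=\rho(y)(1+O(\ell\Gamma))$. Therefore
\[
A_t(y)=(4\pi t)^{-2}\bigl(1+O(\ell/\sqrt t+t\Gamma^2)\bigr).
\]
This range of $t$ contributes $(16\pi^2)^{-1}\log((\ell\Gamma)^{-2})+O(1)$ to (\ref{eq:Psi}). By (\ref{eq:At}), the other values of $t$ contribute $O(\log\Lambda)$. So, uniformly on $\Omega$,
\[
\Psi=\frac h{32\pi^2}+O(\log\Lambda)=\frac{\log(n\rho)}{32\pi^2}+O(\log\Lambda).
\]
By (\ref{eq:vol}), the error term, the set $\{n\rho\ge1\}\setminus\Omega$ and the integral over $\Omega^c$ together contribute $O(b_4\log\Lambda)=o(\sigma_n^2)$.
\end{proof}

The last lemma supplies the stochastic bounds used in Section~\ref{sec:diff}, in the notation introduced there.

\begin{lemma}\label{lem:stoch}
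For $q\ge4$,
\[
n\int\lambda^q\dd(\mu_n+\mu)+n\|\nabla H\|_q^q+nW_q^q\preceq b_q .
\]
Moreover, $n\|H\|_2^2\preceq\sigma_n^2$, $K\preceq1$, and $D\preceq\Lambda^{-r}$ for every $r>0$.
\end{lemma}

\begin{proof}
\textit{Step 1.} By Rosenthal's inequality for nonnegative variables, the $L^j(\pr)$-norm of $\sum_i\lambda(X_i)^q$ is at most
\[
Cn\|\lambda\|_q^q+C\bigl(n\|\lambda\|_{qj}^{qj}\bigr)^{1/j}.
\]
Lemma~\ref{lem:geom}(c) thus bounds the first term.

Let $S$ be a sum of independent centered vectors in a Hilbert space, each of norm at most $a$. Then $\ex[|S|^j]^{1/j}\le C_j(\ex[|S|^2]^{1/2}+a)$ by the Hoffmann-J{\o}rgensen inequality \cite[Chapter 6]{LT}. The summands of $H$ have $L^2(\mu)$-norm at most $Cn^{-1/2}$. With Lemma~\ref{lem:HS}, this gives $n\|H\|_2^2\preceq\sigma_n^2$.

Fix $x$. By Lemma~\ref{lem:green}(b), applied to $\kappa_y/(C\sqrt n)$, the summands of $\nabla H(x)$ are bounded by $C\lambda(x)$. If $\|f\|_2\le1$, then $Q^*f=\int f(y)\kappa_y\dd\mu(y)$ satisfies
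\[
\|Q^*f\|_2\le C,\qquad(Q^*f)^2\le\int\kappa_y^2\dd\mu(y)\le Cn .
\]
By duality and Lemma~\ref{lem:green}(b), each partial derivative therefore satisfies
\[
\ex|\partial_iH(x)|^2\le\frac1n\int|\partial_iG\kappa_y(x)|^2\dd\mu(y)=\frac1n\sup_{\|f\|_2\le1}|\partial_iGQ^*f(x)|^2\le C\lambda(x)^2 .
\]
So $\nabla H(x)/\lambda(x)$ has moments of all orders, uniformly in $x$ and $n$. Minkowski's inequality and Lemma~\ref{lem:geom}(c) give $n\|\nabla H\|_q^q\preceq b_q$.

\textit{Step 2.} We bound $W_q$ by a negative Sobolev norm, as in \cite{AST,Led17,Pey}. Let $f:=\frac1n\sum_i\kappa_{X_i}$. Then $W_q^q(\mu_n,f\mu)\le C\int\lambda^q\dd\mu_n$. For $\xi\in C_c^\infty$,
\[
\langle\xi,f-1\rangle=\int\nabla\xi\cdot\nabla H\dd\mu+\int(Q\xi-\xi)\dd\mu .
\]
Lemma~\ref{lem:taylor}(a), with the conjugate exponent $q'$, gives $|Q\xi-\xi|\le C\lambda(m+Qm)$. The last integral is thus at most $C\|\lambda\|_q\|\nabla\xi\|_{q'}$ in absolute value. By the Hahn--Banach theorem, there is a vector field $F$ with
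\[
\langle\xi,f-1\rangle=\int\nabla\xi\cdot F\dd\mu,\qquad\|F\|_q\le\|\nabla H\|_q+C\|\lambda\|_q .
\]
The curve $\nu_t:=(1-t+tf)\mu$ solves the continuity equation with velocity $F/(1-t+tf)$. The $L^q(\nu_t)$-norm of this velocity is at most $(1-t)^{1/q-1}\|F\|_q$. The time integral of that norm bounds the $W_q$-distance between the endpoints \cite[Theorem 8.3.1]{AGS}. Hence $W_q(f\mu,\mu)\le q\|F\|_q$, and $nW_q^q\preceq b_q$.

\textit{Step 3.} Given $X_i$, the variable $N_i'-1$ is binomial, and its mean is at most $C(1+h_+(X_i))$ by Lemma~\ref{lem:geom}(b). For all $t$ above a constant, the exponential Markov inequality, a union bound and (\ref{eq:vol}) give
\[
\pr\Bigl[\max_i\frac{N_i'}{1+h_+(X_i)}>t\Bigr]\le n\int e^{-(t-C)(1+h_+)}\dd\mu\le Ce^{-t}\,n\int e^{-h_+}\dd\mu\le C\Lambda^de^{-t}.
\]
Thus $K\preceq1$. In the same way, $\pr[i\in J\mid X_i]\le Ce^{-\log^2\Lambda}$. Since $\ell'^4\le C\Lambda^2\lambda^4$, the mean of $D$ decays faster than any power of $\Lambda$, while $D\preceq\Lambda^2b_4$ by Step 1. The inequality $\ex D^j\le(\ex D)^{1/2}(\ex D^{2j-1})^{1/2}$ completes the proof.
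\end{proof}

\end{document}
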